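\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[english]{babel}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Hi}{\mathcal H}
\newcommand{\B}{\mathcal B}
\newcommand{\K}{\mathcal K}
\newcommand{\D}{\mathcal D}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\bz}{\mathbf z}
\newcommand{\bx}{\mathbf x}
\newcommand{\um}{\underline m}
\newcommand{\pf}{\noindent{\it Proof. }}
\newcommand{\fin}{\hfill$\Box$\medskip}

\begin{document}

\title{{\sc Equidistribution beyond the Ehrenfest time and quantum unique ergodicity for almost every perturbed hyperbolic toral automorphism}}
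\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We perturb a quantized hyperbolic automorphism of the $2d$-torus by a smooth Hamiltonian that does not depend on $\hbar$. For almost every small Hamiltonian, evolved coherent states are equidistributed at all times between an explicit multiple of $|\ln\hbar|$ and $|\ln\hbar|^{2-\nu}$. No pinching condition is needed. For almost every Hamiltonian for which the perturbed map is Anosov, we prove quantum unique ergodicity, with a logarithmic rate. The main tool is a count of the classical orbits whose actions are correlated.
\end{abstract}

\section{Introduction}

Quantum unique ergodicity asserts that all eigenfunctions of a chaotic system equidistribute in the classical limit, whereas the Schnirelman theorem gives this only for most of them. It was conjectured in negative curvature by Rudnick and Sarnak \cite{RS}, and it is known for Hecke eigenfunctions \cite{Li,KR}. For linear hyperbolic maps of the torus it is false \cite{FNDB}. For Anosov systems without arithmetic structure, the limit measures are known to have positive entropy \cite{An,AN} and, on surfaces, full support \cite{DJN}. See \cite{No} for a recent survey.

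The obstacle is the lack of control on the quantum dynamics at long times. A basic test case is the evolution of a coherent state $\varphi^a_\kappa$ under
$$U_g=e^{-i\Op(g)/\hbar}M(A),$$
the quantization of a hyperbolic matrix $A$ followed by the flow of a Hamiltonian $g$. One asks for which times
\begin{equation}\label{goal}
\langle U_g^t\varphi^a_\kappa,\Op(f)U_g^t\varphi^a_\kappa\rangle\longrightarrow\int_{\T^{2d}}f(x)\,dx,\qquad\hbar\to0 .
\end{equation}
Let $d=1$, let $\Gamma_A$ be the Lyapunov exponent and put $t_E=|\ln\hbar|/\Gamma_A$. The linear case was treated by Bonechi and De Bi\`evre \cite{BnDB}. For small analytic $g$, Bouclet and De Bi\`evre \cite{BDB} proved (\ref{goal}) for standard coherent states between about $\frac12t_E$ and $\frac23t_E$. Their argument extends to $d>1$ under the pinching condition $3\Gamma_{\max}<4\Gamma_{\min}$ on the exponents of $A$. Schubert \cite{Sch} has a related result for Lagrangian states. According to Faure \cite[\S1.2]{Fa}, Nonnenmacher reached $\frac32t_E$, which is the longest range we know of. At that time different branches of the evolved state begin to interfere, and for $g=0$ the state can even revive at time $2t_E$ \cite{FNDB}. Faure expresses the expectation that, for a generic map, the branches are uncorrelated and equidistribution persists.

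We prove this for almost every $g$, with respect to Gaussian measures of full support in $C^\infty(\T^{2d})$. The Hamiltonian is drawn once and then kept fixed as $\hbar\to0$. Theorem \ref{coherent} says that, for almost every small $g$ and in any dimension, (\ref{goal}) holds uniformly in $a$ for
\begin{equation}\label{range}
\frac{\um}{\Gamma}\,|\ln\hbar|\le t\le|\ln\hbar|^{2-\nu}.
\end{equation}
Here $\nu>0$ is arbitrary, $\Gamma$ is any number smaller than $\Gamma_{\min}$, and $\hbar^{\um}$ is the initial size of the state ($\um=\frac12$ for standard coherent states). The lower end corresponds to that of \cite{BDB}. The upper end exceeds every multiple of the Ehrenfest time.

The same method applies to arbitrary states. For almost every $g$ such that the classical map is Anosov, every state is equidistributed at most times of any interval of length $T\gg|\ln\hbar|$ (Theorem \ref{allstates}). In particular, \emph{all} normalized eigenvectors $\psi$ of $U_g$ satisfy
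\begin{equation}\label{que}
\Big|\langle\psi,\Op(f)\psi\rangle-\int_{\T^{2d}}f\Big|\le C|\ln\hbar|^{-1/2+\nu}
\end{equation}
(Corollary \ref{QUE}). For these maps there is thus no strong scarring at all, whereas \cite{BDB} excludes only rapid concentration on periodic orbits.

The proofs go as follows. Because $g$ enters through $g/\hbar$, an independent component $\hbar w$ of $g$ leaves the classical trajectories essentially unchanged but gives each of them a random phase. The field $w$ oscillates at scale about $e^{-\ell}$, with $\ell$ slightly smaller than $|\ln\hbar|$. Two orbits of length $t$ have correlated phases only if each is assembled from pieces of the other of length about $\ell$. This can be done in roughly $t^{Ct/\ell}$ ways, which is negligible compared with the exponential number of orbits. We therefore get square root cancellation in sums over orbits. For coherent states, we combine this with the rarity of close encounters between orbits. For eigenstates, we apply it to a damped propagator, and then use complex interpolation to recover the derivative with respect to the damping.

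Several ingredients have precedents. Random phases produced by $\hbar$-dependent perturbations are used by Ingremeau and Vogel \cite{IV} for times $o(|\ln\hbar|)$, and by Moy \cite{Moy} for a small multiple of $|\ln\hbar|$; see also \cite{ER}. Gossart \cite{Go} uses the small scales of a fixed random function to decorrelate periodic orbits. Our bound on the contribution of a single orbit is a form of the hyperbolic dispersion estimate of \cite{An,AN}. The interpolation step is the one behind the multivariate Golden--Thompson inequality \cite{SBT}, in the half-disc form of \cite{GLSS}.

The words ``almost every'' cannot be dropped, because of the case $g=0$ and, for $d>1$, of Kelmer's nonlinear examples with scars \cite{Ke}. We do not decide whether the results hold for every genuinely nonlinear map when $d=1$, nor do we exhibit an explicit $g$. Our Hamiltonians are not analytic, so Theorem \ref{coherent} does not formally contain the theorem of \cite{BDB}. Beyond the range (\ref{range}) we control most times, and not all.

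\section{Weyl quantization and propagation of wave packets}

We use the framework of \cite{BoDB,BDB}, and the symbolic calculus as in \cite{Zw}. Throughout, $2\pi\hbar N=1$ with $N$ a large integer, $x=(q,p)\in\R^{2d}$, and $\Op$ is the Weyl quantization. The Hilbert space of the torus, $\Hi=\Hi_\hbar(\kappa)$, has dimension $N^d$. It consists of the tempered distributions on which the phase space translations $W(n)$, $n\in\Z^{2d}$, act by scalars prescribed by $\kappa$. We denote by $S:\mathcal S(\R^d)\to\Hi$ the periodization.

Let $A\in Sp(2d,\Z)$ have no eigenvalue of modulus one. For each $N$ we fix $\kappa$ such that the metaplectic operator $M(A)$ preserves $\Hi$. For real $g\in C^\infty(\T^{2d})$, with Hamiltonian vector field $X_g$ and flow $\phi_g^\tau$, set
$$\Phi_g=\phi_g^1\circ A,\qquad U_g=e^{-i\Op(g)/\hbar}M(A).$$
The map $\Phi_g$ acts on both $\R^{2d}$ and $\T^{2d}$. The operator $U_g$ is unitary on both $L^2(\R^d)$ and $\Hi$, and commutes with $S$.

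Given $\mu\in(0,1)$ and $\varphi\in\mathcal S(\R^d)$ of norm one, the coherent states are
$$\varphi^a=W(a)\big[\hbar^{-d\mu/2}\varphi(\hbar^{-\mu}\,\cdot)\big],\qquad\varphi^a_\kappa=S\varphi^a,$$
and we put $\um=\min(\mu,1-\mu)$. For $\mu=\frac12$ and the standard Gaussian we write $\eta^a$.

Let $d\lambda=(2\pi\hbar)^{-d}dx$. The Bargmann transform $\B\psi(x)=\langle\eta^x,\psi\rangle$ is an isometry from $L^2(\R^d)$ into $\mathcal L=L^2(\R^{2d},\lambda)$. It is also an isometry from $\Hi$ into a space $\mathcal L_\kappa$ of functions satisfying $\Psi(x+n)=\theta_n(x)\Psi(x)$, with the norm of $L^2([0,1)^{2d},\lambda)$. Here the $\theta_n$ are fixed phases. One has
$$\B S=\Sigma\B,\qquad \Sigma\Psi(x)=\sum_{n\in\Z^{2d}}\overline{\theta_n(x)}\,\Psi(x+n).$$
In both settings $\B^*f\B=\Op(f)+O(\hbar)$ in norm, for $f\in C^\infty(\T^{2d})$.

We fix $\sigma\in(0,1)$ and introduce three scales:
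$$\ell=\lceil(\ln N)^{1-\sigma}\rceil,\qquad\rho=e^{-\ell},\qquad r=\sqrt\hbar\,\ln N .$$
Thus $\rho=\hbar^{o(1)}$, while $\rho$ is smaller than any negative power of $\ln N$.

Consider $g=g_0+\hbar w$, where $g_0$ stays in a bounded subset of $C^\infty$ and $\|w\|_{C^j}\le e^{C_j\ell}$ for each $j$. The symbols $X$, $\phi^\tau$, $\Phi$ refer to $g_0$. We assume that $\Phi$ is Anosov, and denote by $J_m(x)$ the unstable Jacobian of $\Phi^m$. The \emph{arcs} of the orbit of $x$ are the curves $\{\phi^{-\tau}\Phi^sx:0\le\tau\le1\}$, $s\ge1$. They carry the measure
$$\omega_{x,m}(\chi)=\sum_{s=1}^m\int_0^1\chi(\phi^{-\tau}\Phi^sx)\,d\tau,\qquad\chi\in C(\T^{2d}).$$

\begin{lemm}\label{kernel}
For $0\le m\le\ell$ there is a kernel $k_m(y,x)$, independent of $w$, with the following properties for large $N$.

\noindent i) $|k_m(y,x)|\le CJ_m(x)^{-1/2}$, and $k_m(y,x)=0$ unless some $z$ satisfies $|z-x|\le r$ and $|\Phi^mz-y|\le r$.

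\noindent ii) The operator $\K_m$ with kernel $k_m(y,x)e^{-i\omega_{x,m}(w)}$ acts on $\mathcal L$ and on $\mathcal L_\kappa$, commutes with $\Sigma$, and satisfies $\|\K_m-\B U_g^m\B^*\|\le\hbar^{1/3}$ on both spaces.

\noindent iii) If $\|f\|_{C^1}\le1$, then $\|\B^*(f\circ\Phi^m)\B-U_g^{-m}\B^*f\B\,U_g^m\|\le\hbar^{1/3}$.
\end{lemm}

\pf We follow the usual Gaussian approximation \cite{CR}. Let $x_\tau$ be the trajectory of $x$ under the alternating action of $A$ and of the flow of $g_0$. Conjugate by $W(x_\tau)$, dilate by $\sqrt\hbar$ and remove the classical action of $g_0$. The evolution generated by $g$ becomes the evolution, with Planck constant one, generated by
\begin{multline*}
\hbar^{-1}\big(g_0(x_\tau+\sqrt\hbar\xi)-g_0(x_\tau)-\sqrt\hbar\,\nabla g_0(x_\tau)\cdot\xi\big)+w(x_\tau+\sqrt\hbar\xi)\\
=w(x_\tau)+\tfrac12\nabla^2g_0(x_\tau)\xi\cdot\xi+\mathcal R_\tau(\xi),
\end{multline*}
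where $|\partial^\alpha\mathcal R_\tau|\le\hbar^{1/2-o(1)}\langle\xi\rangle^3$. The gradient at $0$ and all derivatives of order at least two of this Hamiltonian are bounded. Commutators and Gronwall's lemma show that its evolution grows at most like $e^{C_Mm}=\hbar^{-o(1)}$ in the norm $\sum_{|\alpha|\le M}\|\Op(\xi^\alpha)\,\cdot\,\|$. The same holds without $\mathcal R_\tau$.

Put $v=y-\Phi^mx$. Duhamel's formula in these norms gives, for every $M$,
\begin{equation}\label{gauss}
P^g(y,x):=\langle\eta^y,U_g^m\eta^x\rangle=e^{-i\omega_{x,m}(w)}P(y,x)+O\big(\hbar^{2/5}\langle v/\sqrt\hbar\rangle^{-M}\big).
\end{equation}
Here $P$ does not depend on $w$, and is the overlap of $\eta^y$ with a squeezed Gaussian centered at $\Phi^mx$. With $\Xi=D\Phi^m(x)$,
$$|P|^2=2^d\det(I+\Xi\Xi^T)^{-1/2}e^{-Q/\hbar},\qquad Q=v\cdot(I+\Xi\Xi^T)^{-1}v=\min_\xi\big(|\xi|^2+|v-\Xi\xi|^2\big).$$

Define $k_m=P^{g_0}\mathbf 1_{Q\le r^2/4}$. We have $\det(I+\Xi\Xi^T)^{1/2}\ge J_m(x)$ and $J_m\le e^{Cm}$, so (\ref{gauss}) with $w=0$ gives the bound in i). For the support, take $z=x+\xi$ with $\xi$ the minimizer, and use $e^{Cm}r^2\ll r$.

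Since $Q\ge e^{-Cm}|v|^2$, the Gaussian tail is negligible, and
$$P^g-e^{-i\omega_{x,m}(w)}k_m=O\big(\hbar^{2/5}\langle v/\sqrt\hbar\rangle^{-M}\big).$$
The kernel $P^g$ represents $\B U_g^m\B^*$ on both spaces. The functions $Q$ and $\omega_{x,m}(w)$ are invariant under $(y,x)\mapsto(y+A^mn,x+n)$. Hence $\K_m$ intertwines lattice translations in the same way as $P^g$, so it acts on $\mathcal L_\kappa$ and commutes with $\Sigma$. As $\Phi$ preserves volume, Schur's test proves ii). The same test, applied to $(f(y)-f(\Phi^mx))P^g(y,x)$, proves iii). \fin

\section{Random perturbations of quantized hyperbolic maps}\label{random}

Let $(e_k)_{k\in\Z^{2d}}$ be the real orthonormal trigonometric basis, and let the $\xi_k$ be independent standard Gaussian variables. From now on, ``almost every $g$'' refers to the law of
$$g=g_*+\sum_kc_k\xi_ke_k .$$
Here $g_*\in C^\infty(\T^{2d})$ is any fixed real function, and the $c_k>0$ satisfy, as $|k|\to\infty$,
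\begin{equation}\label{coef}
c_k=O(|k|^{-M})\ \ \mbox{for all }M,\qquad\ln(1/c_k)=O\big((\ln|k|)^{1+\epsilon}\big)\ \ \mbox{for all }\epsilon>0 .
\end{equation}
An example is $c_k=\langle k\rangle^{-\ln\ln(|k|+3)}$. This law has full support in $C^\infty(\T^{2d})$.

Put $K=\rho^{-4}$. By (\ref{coef}), $c_k\ge\hbar K$ for all $|k|\le K$ when $N$ is large. Hence $g$ has the same law as $g_0+\hbar w$, where $g_0$ and $w$ are independent Gaussian functions and
$$w=K\sum_{|k|\le K}\xi_k'e_k$$
with standard $\xi'_k$. We call $w$ \emph{tame} if all $|\xi_k'|\le\ln N$. This fails with probability $O(N^{-\infty})$, and a tame $w$ satisfies $\|w\|_{C^j}\le e^{C_j\ell}$.

Since $\phi_g^1$ preserves $X_g$, we have $\Phi_g^*X_g=A^*X_g$. Define
$$Z_g=\{x\in\T^{2d}:\ X_g\wedge A^*X_g\ \mbox{vanishes at }\Phi_g^sx\mbox{ for every }s\ge0\}.$$
By Appendix \ref{transv}, $Z_g$ is finite for almost every $g$ such that $\Phi_g$ is Anosov. By inner regularity, it suffices to prove our theorems for almost every $g$ in a compact set $\mathcal C\subset C^\infty$ on which $\Phi_g$ is Anosov and $Z_g$ is finite. Fix such a set, and call $g_0$ \emph{admissible} if $g_0+\hbar w\in\mathcal C$ for some tame $w$. Conditioning on $g_0$ and applying the Borel--Cantelli lemma gives the following.

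\begin{lemm}\label{BC}
Let $\mathcal E_N\subset C^\infty$ be Borel sets. Assume that, for large $N$ and every admissible $g_0$,
$$\Pb\big(w\mbox{ is tame and }g_0+\hbar w\in\mathcal E_N\big)\le N^{-2}.$$
Then almost every $g\in\mathcal C$ belongs to only finitely many $\mathcal E_N$.
\end{lemm}

We now fix an admissible $g_0$, so that $\Pb$ and $\E$ refer to $w$ alone. Admissible functions approach $\mathcal C$ in $C^\infty$ as $N\to\infty$. All constants below are therefore uniform in $g_0$. We use three standard properties of Anosov maps \cite{Bo,KH}.
\begin{itemize}
\item The function $\ln J_1$ is H\"older continuous.
\item Every $\epsilon$-pseudo-orbit is $C\epsilon$-shadowed by an orbit.
\item There is a small $\delta_0>0$ such that two orbits which are $\delta_0$-close at all times $|s|\le j$ are $Ce^{-cj}$-close at time $0$.
\end{itemize}

Let $1\le t\le(\ln N)^2$. The letter $L$ stands for any quantity such that
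$$L\le(\ln N)^{C(1+t/\ell)} .$$
Write $t=m_1+\dots+m_b$, with $m_i=\ell$ for $i<b$ and $1\le m_b\le\ell$, and put $t_i=m_1+\dots+m_i$. The kernel of $\K_{m_b}\cdots\K_{m_1}$ is an integral over \emph{chains} $\bx=(x_0,\dots,x_b)$ of
$$k(\bx)e^{-i\omega_\bx(w)},\qquad k(\bx)=\prod_ik_{m_i}(x_i,x_{i-1}),\qquad\omega_\bx=\sum_i\omega_{x_{i-1},m_i}.$$
We only consider chains with $k(\bx)\ne0$. They can be taken in the plane or, for operators on $\mathcal L_\kappa$, in the torus.

By Lemma \ref{kernel}, a chain defines a $2r$-pseudo-orbit. It therefore \emph{follows} some point $z$, meaning that $\dist(x_i,\Phi^{t_i}z)\le Cr$ for all $i$. Inside each block the two trajectories then remain $\hbar^{1/2-o(1)}$-close. Writing $\|\cdot\|_*$ for the norm dual to $C^1(\T^{2d})$, we obtain
\begin{equation}\label{follow}
|k(\bx)|\le LJ_t(z)^{-1/2},\qquad\|\omega_\bx-\omega_{z,t}\|_*\le\hbar^{1/3}.
\end{equation}
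Moreover each $x_i$ lies in a ball of $\lambda$-measure $C(\ln N)^{2d}$. Integrating over the chains that follow a given $z$ thus costs only a factor $L$.

Let $R\le4\ln N$. For a family $\bz=(z_1,\dots,z_R)$, set $\omega_\bz=\sum_i\omega_{z_i,t}$. We say that $\bz$ and $\bz'$ are \emph{linked} if $\|\omega_\bz-\omega_{\bz'}\|_*\le\rho^3$.

\begin{lemm}\label{decor}
Suppose that $\bz$ and $\bz'$ are not linked. Let the chains $\bx_i$, $\bx_i'$ follow $z_i$, $z_i'$, and put $\omega=\sum_i(\omega_{\bx_i}-\omega_{\bx_i'})$. Then $|\E\,e^{-i\omega(w)}|\le e^{-1/\rho}$.
\end{lemm}

\pf By (\ref{follow}), some $\chi$ with $\|\chi\|_{C^1}\le1$ has $|\omega(\chi)|\ge\rho^3/2$. By Jackson's theorem, $\chi$ is uniformly within $C/K=C\rho^4$ of a trigonometric polynomial $\chi_K$ of degree at most $K$. The total variation of $\omega$ is at most $2Rt$, so $|\omega(\chi_K)|\ge\rho^3/4$. Since $\|\chi_K\|_{L^2}\le2$, the centered Gaussian variable $\omega(w)$ has variance
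$$K^2\sum_{|k|\le K}\omega(e_k)^2\ge\rho^{-2}/64 .$$
The claim follows. \fin

The next lemma is the main ingredient of both theorems.

\begin{lemm}\label{count}
Given $\bz$, the points that occur in families linked to $\bz$ can be divided into at most $L$ classes, such that two points of the same class have $\delta_0$-close orbits at all times $0\le s\le t$.
\end{lemm}

\pf Let $z'$ occur in a family $\bz'$ linked to $\bz$. We first claim that
\begin{equation}\label{arcs}
\mbox{for $1\le s\le t$, the point $\Phi^sz'$ is within $\rho$ of one of the $Rt$ arcs of $\bz$.}
\end{equation}
Indeed, let $\chi\ge0$ be supported in the ball $B(\Phi^sz',\rho)$, equal to $1$ on the ball of half that radius, with $\|\chi\|_{C^j}\le C_j\rho^{-j}$. Then $\omega_{\bz'}(\chi)\ge c\rho$, while $|\omega_{\bz'}(\chi)-\omega_\bz(\chi)|\le C\rho^2$. So $\omega_\bz(\chi)\ne0$, which proves (\ref{arcs}).

By compactness of $\mathcal C$, we may assume that $g_0$ lies in a small neighborhood of a fixed $g_1\in\mathcal C$. Let $Z=Z_{g_1}$, and choose $\delta_1\le\delta_0/2$ much smaller than the distances between points of $Z$. If the neighborhood is small enough, two facts hold.
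\begin{itemize}
\item[(a)] If a segment of a $\Phi$-orbit stays within $\delta_1$ of $Z$, the nearest points of $Z$ form a segment of a $\Phi_{g_1}$-orbit.
\item[(b)] If $\dist(x,Z)\ge\delta_1$, then $|X\wedge\Phi^*X|\ge c$ at $\Phi^jx$ for some $0\le j\le j_0$.
\end{itemize}
Here $c$ and $j_0$ are constants, obtained by compactness from the definition of $Z$.

Cut each arc of $\bz$ into a bounded number of subarcs of small duration $c'$. Let $x$ be a point where $|X\wedge\Phi^*X|\ge c$. Suppose that $x,y$ are within $\rho$ of one subarc, and that $\Phi x,\Phi y$ are within $\rho$ of another. Then
$$y-x=\alpha X(x)+O(\rho+\alpha^2)=\beta\,\Phi^*X(x)+O(\rho+\beta^2)$$
for some $|\alpha|,|\beta|\le c'$. Transversality gives $|\alpha|+|\beta|\le C(\rho+\alpha^2+\beta^2)$, and hence $|y-x|\le C\rho$.

Now divide the times $1\le s<t-j_0$ into $O(1+t/\ell)$ intervals of length at most $c''\ell$. For each interval we record some data about $z'$.

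If the orbit stays within $\delta_1$ of $Z$ during the interval, we record the point of $Z$ nearest to its first position. By (a), this determines the orbit up to $\delta_0$ on the interval.

Otherwise, (b) provides a time $s$, in the interval or at most $j_0$ steps later, at which $|X\wedge\Phi^*X|\ge c$. We record $s$ and the two subarcs given by (\ref{arcs}) at times $s$ and $s+1$. There are at most $C\ell(Rt)^2\le(\ln N)^C$ possibilities. These data determine $\Phi^sz'$ up to $C\rho$. They thus determine the orbit on the interval up to $C\rho e^{Cc''\ell}\le\delta_0$, provided $c''$ is small.

At the boundedly many remaining times, we record the position in a fixed partition of diameter $\delta_0$. The number of possible records is at most $L$. \fin

For small perturbations we also need a more precise form of (\ref{arcs}).

\begin{lemm}\label{points}
Assume that $\|g_0\|_{C^2}$ is small and that $\bz,\bz'$ are linked. Then every point $x'=\Phi^sz_i'$, $1\le s\le t$, is within $C\rho$ either of a point $\Phi^{s'}z_j$, or of a point $\phi^{-1}\Phi^{s'}z_j'$ with $(j,s')\ne(i,s)$. In both cases $1\le s'\le t$.
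\end{lemm}

\pf Take $\chi$ as in the previous proof. Then $|(\omega_{\bz'}-\omega_\bz)(X\chi)|\le C\rho$. On the other hand,
$$(\omega_{\bz'}-\omega_\bz)(X\chi)=\sum_{j,s'}\Big(\chi(\Phi^{s'}z_j')+\chi(\phi^{-1}\Phi^{s'}z_j)-\chi(\Phi^{s'}z_j)-\chi(\phi^{-1}\Phi^{s'}z_j')\Big).$$
As $\chi(x')=1$, one of the terms with a minus sign is nonzero. This proves the claim, except when that term is $\chi(\phi^{-1}x')$. In that case $|X(x')|\le C\rho$, because $X$ is $C^1$-small. The arc given by (\ref{arcs}) then has length $O(\rho)$, so its endpoint $\Phi^{s'}z_j$ is within $C\rho$ of $x'$. \fin

\section{Equidistribution of time-evolved states}

\subsection{Coherent states}\label{coh}

Let $E^u$, $E^s$ be the unstable and stable spaces of $A$, and let $\Gamma_{\min}$ be its smallest positive Lyapunov exponent. The state $\varphi^a$ is concentrated along $a+\Lambda$, where
$$\Lambda=\{p=0\}\ \mbox{ if }\mu<\tfrac12,\qquad\Lambda=\{q=0\}\ \mbox{ if }\mu>\tfrac12,\qquad\Lambda=E^u\ \mbox{ if }\mu=\tfrac12 .$$
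We assume that
\begin{equation}\label{trans}
\Lambda\cap E^s=\{0\}.
\end{equation}
This is automatic if $\mu=\frac12$. It is also automatic if $d=1$, since $E^s$ then has irrational slope.

Fix $0<\Gamma<\Gamma'<\Gamma_{\min}$. Take linear symplectic coordinates $(u,v)\in E^u\times E^s$, orthonormal for a norm adapted to $A$. After a rescaling $(u,v)\mapsto(cu,v/c)$, the space $\Lambda$ is a graph over $E^u$ of slope as small as we wish. Cone invariance and the graph transform \cite{KH} then give $\delta>0$ such that, if $\|g\|_{C^2}<\delta$, the map $\Phi=\Phi_g$ is Anosov and has the following two properties.

\smallskip
\noindent(P1) For $s\ge0$, $\Phi^s(a+\Lambda)$ is a Lagrangian graph $v=h_s(u)$ with $\|Dh_s\|\le1$. All higher derivatives of $h_s$ are bounded uniformly in $s$ and $a$. Along these graphs, $\Phi$ expands $u$ by at least $e^{\Gamma'}$. The functions $Y_s=v-h_s(u)$ satisfy
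$$Y_{s+1}\circ\Phi=\Theta_sY_s,\qquad\|\Theta_s\|\le e^{-\Gamma'},$$
where the matrix $\Theta_s(u,v)$ has uniformly bounded derivatives. It is the average of $\partial_v(Y_{s+1}\circ\Phi)$ over the segment from $(u,h_s(u))$ to $(u,v)$.

\smallskip
\noindent(P2) There are an invariant cone $\mathcal V$, containing a basis of $\Lambda$, and numbers $1<\gamma_-\le\gamma_+<\gamma_-^2$ such that $\|D\Phi\|\le\gamma_+$ and $|D\Phi\,\xi|\ge\gamma_-|\xi|$ for $\xi\in\mathcal V$. One takes a thin cone around the space of vectors with the largest Lyapunov exponent for $A$.

\smallskip
We proceed in two steps. The first is deterministic and concerns the evolution in the plane, where the state has a single branch.

\begin{prop}\label{plane}
Let $\|g\|_{C^2}<\delta$ and $f\in C^\infty(\T^{2d})$. As $\hbar\to0$,
$$\langle U_g^t\varphi^a,\Op(f)U_g^t\varphi^a\rangle_{L^2(\R^d)}\to\int_{\T^{2d}}f,$$
uniformly in $a$ and in $t\ge\um|\ln\hbar|/\Gamma$.
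\end{prop}

\pf Here $\Phi=\Phi_g$. By metaplectic covariance we may use $u$ as the position variable. Put $\psi_s=U_g^s\varphi^a$ and $y_s=\|\Op(Y_s)\psi_s\|$. By the choice of $\Lambda$, we have $y_0\le C\hbar^{1-\um}$.

All derivatives of $Y_s$ of positive order are bounded. Egorov's theorem for one step and the composition formula therefore give, in operator norm,
$$U_g^{-1}\Op(Y_{s+1})U_g=\Op(\Theta_s)\Op(Y_s)+O(\hbar).$$
By the sharp G\aa rding inequality, $\|\Op(\Theta_s)\|\le e^{-\Gamma'}+C\hbar$. Hence
$$y_{s+1}\le(e^{-\Gamma'}+C\hbar)y_s+C\hbar .$$
Fix $j$ and let $s=t-j$. Since $\Gamma<\Gamma'$, we get $y_s\le C\hbar$ for small $\hbar$, with $C$ independent of $j$.

As $h_s$ is real and $\Op(Y_s)=-i\hbar\nabla-h_s(u)$, the density $\varrho=|\psi_s|^2$ satisfies $\|\nabla\varrho\|_{L^1}\le2y_s/\hbar\le C$. Moreover, $F=f\circ\Phi^j$ can be written as $F(u,h_s(u))+F_1\cdot Y_s$, where $F_1$ is bounded with all its derivatives. Egorov's theorem for $j$ steps thus yields
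$$\langle\psi_t,\Op(f)\psi_t\rangle=\int f\big(\Phi^j(u,h_s(u))\big)\varrho(u)\,du+O_j(\hbar).$$
Let $\hbar\to0$, then $j\to\infty$, and apply Lemma \ref{graphs}. \fin

The second step shows that the interference terms created by periodization are small.

\begin{prop}\label{unfold}
Let $0<\nu<1$. For almost every $g$ with $\|g\|_{C^2}<\delta$, and all $f\in C^\infty(\T^{2d})$,
$$\langle U_g^t\varphi_\kappa^a,\Op(f)U_g^t\varphi_\kappa^a\rangle_\Hi-\langle U_g^t\varphi^a,\Op(f)U_g^t\varphi^a\rangle_{L^2(\R^d)}\to0,$$
uniformly in $a$ and in $1\le t\le|\ln\hbar|^{2-\nu}$.
\end{prop}

\pf We use the setting of Section \ref{random}, with $\mathcal C\subset\{\|g\|_{C^2}<\delta\}$ and $\sigma=\nu/4$. In our range of times,
\begin{equation}\label{Lsmall}
L=\rho^{-o(1)} .
\end{equation}
By density it suffices to treat countably many $f$, with $|f|\le1$. Both terms are periodic and $N^C$-Lipschitz in $a$, so it suffices to consider $N^C$ values of $a$. By Lemma \ref{BC}, we only have to show that, for given $a$ and $t$, the difference is $o(1)$ outside an event of probability $O(N^{-\infty})$.

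\smallskip
\noindent{\it Step 1: expansion over pairs of orbits.}
Integration by parts, in the position representation if $\mu\le\frac12$ and in the momentum representation otherwise, gives
$$|\B\varphi^a(x)|\le C_M\big(\sqrt\hbar/\hbar^{\um}\big)^{d/2}\big\langle|x-a|/\hbar^{\um}\big\rangle^{-M}\big\langle\dist(x,a+\Lambda)/\sqrt\hbar\big\rangle^{-M}.$$
Let $\Psi_0$ be the restriction of $\B\varphi^a$ to the set where $|x-a|\le\hbar^{\um}\ln N$ and $\dist(x,a+\Lambda)\le r$. The discarded part is $o(1)$ in $\mathcal L$, and its periodization is $o(1)$ in $\mathcal L_\kappa$. Put $\Psi=\K_{m_b}\cdots\K_{m_1}\Psi_0$. By Lemma \ref{kernel}, for tame $w$ the difference to be estimated equals $I+o(1)$, where
$$I=\int_{[0,1)^{2d}}f|\Sigma\Psi|^2d\lambda-\int_{\R^{2d}}f|\Psi|^2d\lambda=\sum_{n\ne0}\int_{\R^{2d}}f(y)\overline{\theta_n(y)\Psi(y)}\,\Psi(y+n)\,d\lambda(y).$$
This quantity is defined for every $w$.

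Let $\D$ be the ball of $a+\Lambda$ with center $a$ and radius $\Delta=C\hbar^{\um}\ln N$. To each $z\in a+\Lambda$ with $u(\Phi^tz)\in r\Z^d$, attach the cell
$$\D_z=\{y\in a+\Lambda:\ u(\Phi^ty)-u(\Phi^tz)\in[0,r)^d\}.$$
Its images at times $0\le s\le t$ have diameter $O(r)$. Let $E$ be the set of those $z$ with $\D_z\subset\D$; then $|E|\le N^Ce^{Ct}$. By bounded distortion,
$$\pi_z:=|\D_z|/|\D|\asymp(r/\Delta)^dJ_t(z)^{-1}.$$

Every chain starting in the support of $\Psi_0$ follows a point of $E$. Indeed, let $(y_s)$ be the associated pseudo-orbit. By (P1), $|Y_s(y_s)|\le Cr$ for all $s$. Choose $z$ with $|u(\Phi^tz)-u(y_t)|\le Cr$. Backward contraction along the graphs gives $|\Phi^sz-y_s|\le Cr$ for all $s\le t$. In particular $z\in E$, if the constant in $\Delta$ is large enough.

Assign one such $z$ to each chain, independently of $w$. Then $I=\sum_{(z,z')\in\mathcal P}I_{z,z'}$, where $\mathcal P$ is the symmetric set of pairs for which $\Phi^tz-\Phi^tz'$ is within $Cr$ of $\Z^{2d}\setminus\{0\}$. By (\ref{follow}), $I_{z,z'}$ is the integral of $e^{-i(\omega_\bx-\omega_{\bx'})(w)}$, over chains following $z$ and $z'$, against a nonrandom complex measure of mass at most $L\sqrt{\pi_z\pi_{z'}}$.

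Take $R=2\lceil\ln N\rceil$ and put $\pi_\bz=\prod_i\pi_{z_i}$. Write $\bz\sim\bz'$ if these families of $E^R$ are linked and $(z_i,z_i')\in\mathcal P$ for all $i$. Expanding $I^{R/2}\bar I^{R/2}$ and using Lemma \ref{decor}, we get
\begin{equation}\label{moment}
\E|I|^R\le L^R\sum_{\bz\sim\bz'}\sqrt{\pi_\bz\pi_{\bz'}}+e^{-1/(2\rho)} .
\end{equation}

\smallskip
\noindent{\it Step 2: each $\bz$ has at most $L^R$ partners $\bz'$.}
Consider two candidates for $z_i'$ in the same class of Lemma \ref{count}. They are $2\Delta$-close in the plane at time $0$, and $\delta_0$-close in the torus up to time $t$. So they remain close in the plane. At time $t$, both are within $Cr$ of $\Phi^tz_i$ modulo $\Z^{2d}$, hence within $Cr$ of each other. By the definition of $E$, each class thus contains $O(1)$ candidates.

\smallskip
\noindent{\it Step 3: partners have many close encounters.}
Call a time $s$ \emph{late} if $\Phi^s\D$ has diameter at least $\frac12$ in the plane. Say that the index $i$ has an \emph{encounter} in $\bz$ if
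\begin{equation}\label{enc}
\dist_{\T^{2d}}\big(\Phi^sz_i,\ \phi^{-e}\Phi^{s'}z_j\big)\le C\rho^{1/2}
\end{equation}
for some $e\in\{0,1\}$ and some $(j,s')\ne(i,s)$, with $1\le s,s'\le t$ and $s$ late. Let $\mathcal X$ be the set of families in which at least $R/2$ indices have an encounter. We claim that $\bz\sim\bz'$ implies $\bz\in\mathcal X$ or $\bz'\in\mathcal X$.

Fix $i$, let $n\ne0$ be the lattice vector associated with $(z_i,z_i')$, and put
$$d_s=|\Phi^sz_i-\Phi^sz_i'-A^{s-t}n| .$$
Then $d_t\le Cr$, $d_0\ge\frac12$ and $d_{s-1}\le Cd_s$. So there is $s\ge1$ with $\rho^{1/2}\le d_s\le C\rho^{1/2}$. This time is late, because $A^{s-t}n$ is a nonzero lattice vector.

Apply Lemma \ref{points} to $\Phi^sz_i'$. In the first case of that lemma we have $(j,s')\ne(i,s)$, since $d_s\gg\rho$, and so $i$ has an encounter in $\bz$. In the second case $i$ has an encounter in $\bz'$. This proves the claim.

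\smallskip
\noindent{\it Step 4: encounters are rare.}
Replacing $z_i$ by any point of its cell only changes the constant in (\ref{enc}). We may thus bound $\sum_{\bz\in\mathcal X}\pi_\bz$ by taking the $z_i$ independent and uniformly distributed in $\D$.

Fix $R/2$ indices $i$ and, for each, the data $(j_i,s,s',e)$. There are at most $(4Rt^2)^R$ choices. The graph with edges $i\to j_i$, loops removed, has out-degree at most one, so it is $3$-colorable. We can therefore select a set $\mathcal I$ of at least $R/6$ of these indices such that, for $i\in\mathcal I$, either $j_i=i$ or $j_i\notin\mathcal I$.

Condition on the points with index outside $\mathcal I$. The events (\ref{enc}) for $i\in\mathcal I$ become independent. By Lemma \ref{small}, each has probability at most $C\rho^{1/2}$. Hence
$$\sum_{\bz\in\mathcal X}\pi_\bz\le(4Rt^2)^R(C\rho^{1/2})^{R/6}\le\rho^{R/20}.$$

\smallskip
By Steps 2 and 3 and the Cauchy--Schwarz inequality,
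$$\sum_{\bz\sim\bz'}\sqrt{\pi_\bz\pi_{\bz'}}\le2\Big(\sum_{\bz\sim\bz',\ \bz\in\mathcal X}\pi_\bz\Big)^{1/2}\Big(\sum_{\bz\sim\bz'}\pi_{\bz'}\Big)^{1/2}\le2L^R\rho^{R/40}.$$
With (\ref{Lsmall}) and (\ref{moment}), this gives $\E|I|^R\le\rho^{R/50}$. Therefore
$$\Pb\big(|I|>\rho^{1/100}\big)\le\rho^{R/100}\le N^{-\ell/50},$$
which completes the proof. \fin

Together, the two propositions prove our first main result.

\begin{theo}\label{coherent}
Let $d\ge1$, $0<\mu<1$ and $0<\Gamma<\Gamma_{\min}$, and assume (\ref{trans}). There is $\delta>0$ such that, for almost every $g$ with $\|g\|_{C^2}<\delta$, for all $\nu>0$ and all $f\in C^\infty(\T^{2d})$,
$$\langle U_g^t\varphi^a_\kappa,\Op(f)U_g^t\varphi^a_\kappa\rangle_\Hi\to\int_{\T^{2d}}f(x)\,dx,\qquad\hbar\to0,$$
uniformly in $a\in\R^{2d}$ and in
$$\frac{\um}{\Gamma}|\ln\hbar|\le t\le|\ln\hbar|^{2-\nu}.$$
\end{theo}

\subsection{Arbitrary states and eigenstates}

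Here $g$ need not be small. For a unit vector $\psi\in\Hi$, put
$$Q_s(f,\psi)=\langle U_g^s\psi,\Op(f)U_g^s\psi\rangle-\int_{\T^{2d}}f .$$

\begin{theo}\label{allstates}
For almost every $g$ such that $\Phi_g$ is Anosov, the following holds. For all $f\in C^\infty(\T^{2d})$ and $0<\alpha<1$, there is $C$ such that
$$\Big|\frac1T\sum_{s=0}^{T-1}Q_s(f,\psi)\Big|+\frac1T\sum_{s=0}^{T-1}|Q_s(f,\psi)|^2\le C\Big(\frac{|\ln\hbar|}{T}+|\ln\hbar|^{-\alpha}\Big)^{1/2}$$
for all $N$, all $T\ge1$ and all unit vectors $\psi\in\Hi$.
\end{theo}

The time scale cannot be shortened, since a coherent state placed at a fixed point stays there for a time $c|\ln\hbar|$. If $\psi$ is an eigenvector, then $Q_s$ does not depend on $s$, and letting $T\to\infty$ gives the following.

\begin{coro}\label{QUE}
For almost every $g$ such that $\Phi_g$ is Anosov, $U_g$ is quantum uniquely ergodic. More precisely, for all $f\in C^\infty(\T^{2d})$ and $\nu>0$, there is $C$ such that (\ref{que}) holds for every $N$ and every normalized eigenvector of $U_g$.
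\end{coro}

\noindent{\bf Proof of Theorem \ref{allstates}.}
We use the setting of Section \ref{random}, with $\sigma<1-\alpha$. Let first $f$ be real, of mean zero, with $\|f\|_{C^1}\le1$. Let $t=b\ell\le(\ln N)^2$, and put
$$\beta=\Big(\frac{\ln N}{t}+\frac{\ln\ln N}{\ell}\Big)^{1/2},\qquad q_s=\langle U_g^s\psi,\B^*f\B\,U_g^s\psi\rangle .$$
We shall prove that, for $R\in\{1,2\}$ and outside an event of probability $N^{-3}$, every tame $w$ satisfies
\begin{equation}\label{target}
\sum_{s<t}q_s^R\le C\beta t\qquad\mbox{for all unit vectors }\psi .
\end{equation}
We may assume $\beta\le1$. Let $\Phi$ act diagonally on $(\T^{2d})^R$, and put $F=f^{\otimes R}$ and $F_m=\sum_{s<m}F\circ\Phi^s$. On $\mathcal L_\kappa^{\otimes R}$, consider the damped propagator
$$G(\zeta)=\big(\K_\ell^{\otimes R}e^{\zeta F_\ell}\big)^b,\qquad\zeta\in\mathbb C .$$

\smallskip
\noindent{\it Step 1: a Hilbert--Schmidt bound.}
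Let $E\subset\T^{2d}$ be a maximal $(t,r)$-separated set, that is, a maximal set whose distinct points are more than $r$ apart at some time $0\le s\le t$. Every chain in the torus follows a point of $E$.

Sort the points of $E$ according to their itinerary, in a partition of diameter $\delta_0$, during the $C\ln N$ steps before time $0$ and after time $t$. By expansivity, this splits $E$ into at most $N^C$ sets that are $(t,\delta_0)$-separated. It follows that $|E|\le N^Ce^{Ct}$, and that each class in Lemma \ref{count} contains at most $N^C$ points of $E$.

Let $|\zeta|\le2\beta$, and put
$$\varpi(\bz)=e^{\mathrm{Re}\,\zeta\,F_t(\bz)}\prod_iJ_t(z_i)^{-1/2}.$$
The square of the Hilbert--Schmidt norm of $G(\zeta)$ is an integral over two families of $R$ chains with the same endpoints. By (\ref{follow}) and Lemma \ref{decor},
$$\E\|G(\zeta)\|_{HS}^2\le L\sum_{\bz,\bz'\in E^R}\varpi(\bz)\varpi(\bz')\big(\mathbf 1_{\bz,\bz'\ \mathrm{linked}}+e^{-1/\rho}\big).$$
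The symmetric matrix in parentheses has row sums at most $N^CL$, by Lemma \ref{count}. Using Lemma \ref{pressure} and the definition of $\beta$, we find
$$\E\|G(\zeta)\|_{HS}^2\le N^CL\sum_{\bz\in E^R}\varpi(\bz)^2\le N^CL\,e^{C\beta^2t}\le e^{C'\beta^2t}.$$
Integrate over the circle $|\zeta|=2\beta$, and apply Markov's inequality and Cauchy's formula. Since $\ln N\le\beta^2t$, we obtain, outside an event of probability $N^{-3}$,
\begin{equation}\label{disc}
\|G(\zeta)\|\le e^{C\beta^2t}\qquad\mbox{for all }|\zeta|\le\beta .
\end{equation}

\smallskip
\noindent{\it Step 2: interpolation.}
Let $w$ be tame and satisfy (\ref{disc}). For any unit vector $\psi$, consider the entire function
$$H(\zeta)=\big\langle(\B U_g^t\psi)^{\otimes R},G(\zeta)(\B\psi)^{\otimes R}\big\rangle .$$
For imaginary $\zeta$ the operator $e^{\zeta F_\ell}$ is unitary. By Lemma \ref{kernel} ii), $|H|\le1+\hbar^{1/4}$ on the imaginary axis. Parts ii) and iii) of that lemma also give
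$$H(0)=1+O(\hbar^{1/4}),\qquad H'(0)=\sum_{s<t}q_s^R+O(\hbar^{1/4}).$$
Moreover $|H''(\zeta)|\le Ct^2$ for $|\zeta|\le1/t$.

The function $\ln|H|$ is subharmonic in the half-disc $\{|\zeta|<\beta,\ \mathrm{Re}\,\zeta>0\}$. Seen from a real point $\zeta\in(0,\beta)$, the semicircle has harmonic measure $\frac4\pi\arctan(\zeta/\beta)\le\frac{4\zeta}{\pi\beta}$. By (\ref{disc}),
$$\ln|H(\zeta)|\le\hbar^{1/4}+C\zeta\beta t .$$
At $\zeta=\hbar^{1/8}$, Taylor's formula shows that the left side equals $\zeta\sum_{s<t}q_s^R+O(t^2\hbar^{1/4})$. Dividing by $\zeta$ proves (\ref{target}).

\smallskip
\noindent{\it Step 3: conclusion.}
Apply (\ref{target}) to $R=1,2$, to all $t=b\ell\le(\ln N)^2$, and to the functions $f=\pm e_k/\|e_k\|_{C^1}$ with $0<|k|\le\ln N$. The number of cases is bounded by a power of $\ln N$. By Lemma \ref{BC}, almost every $g\in\mathcal C$ satisfies all these inequalities for large $N$.

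Both $|\sum q_s|$ and $(\sum|q_s|^2)^{1/2}$ are seminorms in $f$. Summing the Fourier series of a general smooth $f$, and using $\B^*f\B=\Op(f)+O(\hbar)$, proves the theorem when $T\le(\ln N)^2$ is a multiple of $\ell$. Rounding $T$ down to such a multiple costs $O(\ell/T)$. For $T>(\ln N)^2$, cut the time interval into pieces of length between $\frac13(\ln N)^2$ and $(\ln N)^2$, and use the uniformity in $\psi$. The finitely many remaining values of $N$ are absorbed in $C$. \fin

\appendix

\section{Three estimates on the classical dynamics}

The first estimate is a standard consequence of the thermodynamic formalism.

\begin{lemm}\label{pressure}
Let $g_0$ be admissible and $R\in\{1,2\}$. Let $F$ be a real function on $(\T^{2d})^R$, of mean zero and bounded $C^1$ norm. If $E$ is $(t,\delta_0)$-separated for the diagonal action of $\Phi$, and $|\beta|\le4$, then
$$\sum_{\bz\in E}e^{\beta F_t(\bz)}\prod_iJ_t(z_i)^{-1}\le Ce^{C\beta^2t}.$$
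\end{lemm}

\pf The diagonal action is a volume preserving Anosov map, and is therefore mixing. Let $P(\beta)$ be the pressure of $\beta F-\sum_i\ln J_1(z_i)$. By the Gibbs property, the sum is at most $Ce^{tP(\beta)}$ \cite{Bo}. The function $P$ is analytic \cite{Ru}. Since volume is the equilibrium state for $\beta=0$, we have $P(0)=0$ and $P'(0)=\int F=0$. So $P(\beta)\le C\beta^2$.

By structural stability, nearby maps are conjugate to a fixed one, and the corresponding potentials remain in a compact subset of a H\"older space. This makes the constants uniform. \fin

In the next two lemmas, $\Phi$ satisfies (P1) and (P2) of Section \ref{coh}.

\begin{lemm}\label{graphs}
For $f\in C^\infty(\T^{2d})$,
$$\int f\big(\Phi^j(u,h(u))\big)\varrho(u)\,du\to\int_{\T^{2d}}f,\qquad j\to\infty .$$
The convergence is uniform over graphs with $\|Dh\|\le1$ and $\|D^2h\|\le C$, and over probability densities with $\|\nabla\varrho\|_{L^1}\le C$.
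\end{lemm}

\pf Let $y\in E^s$ with $|y|\le\tau$. Read in the coordinate $u$, the stable holonomy from the graph of $h$ to that of $h+y$ is a homeomorphism $H_y$ with $|H_y-\mathrm{id}|\le C\tau$. It is absolutely continuous, and its Jacobian tends to $1$ uniformly as $\tau\to0$ \cite[Ch.~6]{BS}. Mollifying $\varrho$ at scale $\sqrt\tau$ shows that $\|(H_y)_*\varrho-\varrho\|_{L^1}\to0$ uniformly. Corresponding points have $C\tau$-close forward orbits. So replacing $h$ by $h+y$ changes the integral by $o(1)$ as $\tau\to0$, uniformly in $j$.

Average over $y$ against a smooth probability density $\vartheta$ supported in $|y|\le\tau$. The result is $\int_{\T^{2d}}(f\circ\Phi^j)\,G$, where $G$ is the periodization of $\varrho(u)\vartheta(v-h(u))$. For fixed $\tau$, these densities are bounded in $W^{1,1}(\T^{2d})$, hence relatively compact in $L^1$. Mixing of $\Phi$ then gives uniform convergence. \fin

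\begin{lemm}\label{small}
Let $\D$ be a ball of radius $\Delta$ in $a+\Lambda$ such that $\Phi^s\D$ has diameter at least $\frac12$. Let $G$ be either $\Phi^s-y$ with $y$ fixed, or $\Phi^s-\phi^{-e}\circ\Phi^{s'}$ with $0\le s'\ne s$ and $e\in\{0,1\}$. If $\delta$ is small enough, then
$$\big|\{z\in\D:\ \dist(G(z),\Z^{2d})\le\tau\}\big|\le C\tau|\D| .$$
\end{lemm}

\pf All derivatives are taken along $\Lambda$. Put $n_s(z)=\|D\Phi^s(z)\|$. Since $\mathcal V$ contains a basis of $\Lambda$, this norm is attained, up to a constant, on $\mathcal V$. Hence $n_j\le C\gamma_-^{j-s}n_s$ for $j\le s$. By the chain rule and $\gamma_+<\gamma_-^2$,
$$\|D^2\Phi^s\|\le C\sum_{j<s}\gamma_+^{s-j}n_j^2\le Cn_s^2 .$$
So $1/n_s$ is $C$-Lipschitz on $a+\Lambda$. The assumption on the diameter gives $1/n_s\le C\Delta$ at some point of $\D$, and therefore on all of $\D$.

Let $n=n_s$ in the first case and $n=n_{\max(s,s')}$ in the second. Then $1/n\le C\Delta$ on $\D$, and
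$$cn\le\|DG\|\le Cn,\qquad\|D^2G\|\le Cn^2 .$$
For the lower bound in the second case, test $DG$ on a unit vector of $\mathcal V\cap\Lambda$ that realizes $n$ up to a constant. Its image at the later time is longer than its image at the earlier time by a factor at least $\gamma_-$, while $D\phi^{-1}$ is close to the identity.

On each ball $B(z,c/n(z))$, the map $G$ therefore varies by $O(1)$, and one of its components has a derivative of size at least $cn(z)$ in a fixed direction. The set to be estimated has relative measure $O(\tau)$ in this ball. These balls, for $z\in\D$, lie in a ball of radius $C\Delta$. Vitali's covering lemma concludes the proof. \fin

\section{A transversality lemma}\label{transv}

\begin{lemm}
For almost every $g$ such that $\Phi_g$ is Anosov, the set $Z_g$ is finite.
\end{lemm}

\pf Fix three distinct times $j_1,j_2,j_3\ge0$, and put $y_i=\Phi_g^{j_i}x$. Let $\mathcal O$ be the open set of pairs $(g,x)$ for which the six points $y_i$, $Ay_i$ are distinct and are not zeros of $X_g$. On $\mathcal O$, consider
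$$\mathcal F(g,x)=\big(X_g(y_i),X_g(Ay_i)\big)_{i=1,2,3}\in(\R^{2d}\setminus\{0\})^6 .$$

The derivative of $\mathcal F$ with respect to $g$ is onto. To see this, let $y$ be one of the six points, and vary $g$ in the direction $\tau\chi((\cdot-y)/\tau)$, where $\chi\in C_0^\infty$ and $\nabla\chi(0)$ is prescribed. The variation of $X_g$ is bounded and supported in a ball of radius $O(\tau)$ about $y$. Since $X_g(y)\ne0$, each of the finitely many arcs involved spends a time $O(\tau)$ in this ball. The first variation of the $y_i$ is thus $O(\tau)$. Up to $O(\tau)$, the variation of $\mathcal F$ is then a prescribed vector in the slot of $y$, and zero in the others. Letting $\tau\to0$ proves surjectivity.

By density, $\mathcal O$ is the union over $M$ of the open sets $\mathcal O_M$ on which this derivative is already onto when restricted to the space $V_M$ of trigonometric polynomials of degree at most $M$.

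The three conditions $X_g(y_i)\wedge A^{-1}X_g(Ay_i)=0$ say that $\mathcal F$ belongs to a submanifold of codimension $3(2d-1)>2d$. Freeze the Fourier coefficients of $g$ outside $V_M$. The solutions $(g,x)\in\mathcal O_M$ then form a manifold of dimension less than $\dim V_M$, whose projection to $V_M$ is Lebesgue null. By Fubini's theorem, for almost every $g$ there is no solution with $(g,x)\in\mathcal O$, whatever the three times.

By Sard's theorem, almost every $g$ is also a Morse function. The set $\mathcal N$ consisting of the zeros of $X_g$, their preimages under $A$ and the fixed points of $A$ is then finite. Suppose that the forward orbit of some $x\in Z_g$ had seven points outside $\mathcal N$. We could choose three of them such that the six points $y_i$, $Ay_i$ are distinct, and this would be a solution in $\mathcal O$. So every point of $Z_g$ is periodic, with period at most $|\mathcal N|+6$. An Anosov map has only finitely many such points. \fin

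\end{document}
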